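\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Nb}{\overline{N}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title{Kasparov's $\gamma$-Element and the Principal Series \\ of Complex Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the 1980's, Kasparov introduced a class $\gamma$ of equivariant Fredholm modules that governs the Baum-Connes conjecture with coefficients for a connected Lie group, and for the Lorentz group he realized this class on the principal series. Yuncken later did the same for $SL(3,\C)$. Here we realize $\gamma$, for every complex semisimple group, as a Fredholm module over the flag manifold on the sum of the unitary principal series representations indexed by the Bernstein-Gelfand-Gelfand weights. More generally, we prove that the $\gamma$-element of a real semisimple group can be realized on finitely many principal series representations if and only if the group has one conjugacy class of Cartan subgroups. The proof combines the intertwining operators of Knapp and Stein, estimates for singular Radon transforms, and a degeneration of the chain complex of the Bruhat order.
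\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite center and maximal compact subgroup $K$. For complex $G$, Higson \cite{Hig} turned an analogy of Mackey into a bijection between the tempered dual of $G$ and the unitary dual of its Cartan motion group, and deduced from it the Baum-Connes conjecture with trivial coefficients. The bijection was extended to finite extensions of complex groups by Skukalek \cite{Sku} and to real groups by Afgoustidis \cite{Afg}; see \cite{AC,Gau} for recent refinements. The conjecture with arbitrary coefficients is open for simple groups of higher rank. It asserts that an idempotent $\gamma$ in Kasparov's ring $R(G)=KK^G(\C,\C)$ acts as the identity on the $K$-theory of every reduced crossed product \cite{Kas88,GJV}.

Kasparov showed that restriction identifies $\gamma R(G)$ with the representation ring $R(K)$. Thus an irreducible representation of $K$ has two counterparts on $G$. One is the principal series representation that Higson's bijection attaches to it. The other is a class of Fredholm $G$-modules, and for the trivial representation of $K$ this class is $\gamma$. Kasparov defined $\gamma$ using differential forms on $G/K$, which carry a representation of infinite length. The work on rank one groups of Kasparov \cite{Kas84}, Julg and Kasparov \cite{JK} and Julg \cite{Julg} begins by moving $\gamma$ to the boundary of $G/K$, where it is expressed through finitely many irreducible representations.

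For complex $G$ the natural candidates for these representations are known. Let $H_\mu$ be the unitary principal series representation with discrete parameter $\mu$ and continuous parameter $0$. Weyl's character formula says that the alternating sum of the $H_{w\rho-\rho}$ over the Weyl group restricts to the trivial representation of $K$. The differential operators of the Bernstein-Gelfand-Gelfand complex \cite{BGG} account for this cancellation, but they are unbounded, the complex is not elliptic, and the representations they intertwine are not unitary. Yuncken \cite{Yun11} overcame these difficulties for $SL(3,\C)$, and with Voigt \cite{VY} for its quantum deformation. To our knowledge no other simple group of higher rank has been treated; the problem is discussed in \cite{Yun18,GJV}.

This article solves the problem for all complex semisimple groups. We construct a Fredholm $G$-module over the continuous functions on the flag manifold, with Hilbert space $\bigoplus_w H_{w\rho-\rho}$, whose class in $R(G)$ is $\gamma$. In particular there is a $K$-equivariant unitary operator
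\[ \bigoplus_{w \text{ even}} H_{w\rho-\rho} \longrightarrow \C \oplus \bigoplus_{w \text{ odd}} H_{w\rho-\rho} \]
that commutes with every element of $G$ modulo compact operators. Every class in $\gamma R(G)$, and every class in the even equivariant $K$-homology of the flag manifold of a simply connected $G$, is realized in the same way. The construction applies to all real groups with one conjugacy class of Cartan subgroups, and we show that no other group admits such a model of $\gamma$.

We do not prove a new case of the Baum-Connes conjecture with coefficients. In rank one the boundary model is afterwards deformed to the trivial representation, and in higher rank Lafforgue's strong property (T) \cite{Laf} obstructs that second step.

Section 2 recalls the results of Kasparov, Bruhat, and Knapp and Stein that we use, and shows that the condition on Cartan subgroups is necessary.

Section 3 contains the main estimate. It says that a singular integral along one root subgroup preserves equicontinuity along another. The method is the one developed for singular Radon transforms by Christ \cite{Chr} and by Ricci and Stein \cite{RS}.

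In Section 4 we apply the estimate to intertwining operators. The idea of attaching an ideal of operators to each fibration of the flag manifold is due to Yuncken \cite{Yun11,Yun13}. The difficult point is that operators along one fibration must preserve the ideals of the others, which he checked for $SL(3,\C)$ by explicit harmonic analysis on $SU(3)$. We prove it for intertwining operators, in every rank and type.

In Section 5 we build the Fredholm module. We follow Yuncken in using an operator-valued partition of unity, but we make no use of differential operators. We first shift the weights by $\rho$, so that all the representations involved become equivalent. What remains is then a problem about matrices indexed by the Weyl group, which we solve using the Bruhat order.

Finally, in Section 6 we undo the shift, compute the index, and identify the resulting class with $\gamma$. The main result is Theorem~\ref{main}.

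\section{Kasparov's Results and the Principal Series}

Let $G$ be a noncompact connected semisimple Lie group with finite center, and let $G=KAN$ be an Iwasawa decomposition. Write $M$ for the centralizer of $A$ in $K$, $P=MAN$ for the minimal parabolic subgroup, and
\[ X=G/P=K/M \]
for the flag manifold. Let $\Delta$ be the set of simple restricted roots and $W=N_K(A)/M$ the Weyl group, with simple reflections $s_\alpha$ and length function $\ell$. The group $\Nb$ opposite to $N$ is identified with a dense open subset of $X$, the big cell. For $\alpha\in\Delta$, let $P_\alpha\supset P$ be the parabolic subgroup attached to $\{\alpha\}$, and put
\[ K_\alpha=K\cap P_\alpha,\qquad \Nb_\alpha=\Nb\cap P_\alpha. \]
The fibers of $X\to G/P_\alpha$ meet the big cell in the cosets $x\Nb_\alpha$.

For a finite-dimensional unitary representation $\sigma$ of $M$ on a space $E_\sigma$, we have the unitary principal series representation
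\[ H_\sigma=\Ind_P^G\,\sigma\otimes1\otimes1. \]
Restricting functions to $K$ identifies it with $\Ind_M^K\sigma$, and restricting them to $\Nb$ identifies it with $L^2(\Nb,E_\sigma)$. The algebra $C(X)$ acts on $H_\sigma$ by multiplication.

If $G$ acts unitarily on a Hilbert space, we write $g(T)=gTg^{-1}$ for an operator $T$, and call $T$ \emph{$G$-continuous} if $g\mapsto g(T)$ is norm continuous. We denote the compact operators by $\cK$. A \emph{Fredholm $G$-module} is a graded unitary representation of $G$ together with an odd, self-adjoint, $G$-continuous operator $F$ such that $F^2-1$ and all $g(F)-F$ are compact. It is a module \emph{over $C(X)$} if in addition $C(X)$ acts covariantly and commutes with $F$ modulo $\cK$. Such modules define classes in $R(G)$ and in $KK^G(C(X),\C)$, respectively. We call a module over $C(X)$ \emph{principal} if its Hilbert space is a finite direct sum of spaces $H_\sigma$, each of them even or odd, with $C(X)$ acting by multiplication.

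Averaging over $K$ changes $F$ by a compact operator, so we may assume that $F$ commutes with $K$. The index of $F$ is then an element of $R(K)$, namely the restriction of the class of the module. Suppose the Hilbert space is a finite sum of spaces $H_{\sigma_i}$, and put $\eta=\sum\pm\sigma_i\in R(M)$, with signs given by the grading. Each $K$-isotypical subspace is finite-dimensional, so Frobenius reciprocity gives
\begin{equation}\label{index}
\langle \tau,\operatorname{Index}F\rangle_K=\langle\tau|_M,\eta\rangle_M \qquad \text{for all } \tau\in\widehat K,
\end{equation}
where the brackets denote inner products of characters.

We need two results of Kasparov.

\begin{thm}\cite[Sections 3.6 and 5]{Kas88}\label{gamma}
The element $\gamma\in R(G)$ is an idempotent that restricts to $1\in R(K)$. For separable $G$-$C^*$-algebras $B$ and $B'$, restriction maps $\gamma KK^G(B,B')$ isomorphically onto $KK^K(B,B')$. The restriction of $\gamma$ to the amenable group $P$ is $1$, and consequently $\gamma$ acts as the identity on $KK^G(C(X),\C)$.
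\end{thm}

\begin{thm}\cite[Theorem 1.4]{Kas88}\label{technical}
Let $\cA$ be a separable $G$-invariant $C^*$-algebra of $G$-continuous operators on a separable Hilbert space, with $\cK\subseteq\cA$. Let $J$ and $J'$ be invariant ideals of $\cA$ with $JJ'\subseteq\cK$. Then there is a $G$-continuous operator $0\le Q\le1$ such that $QJ$, $(1-Q)J'$ and $[Q,\cA]$ are contained in $\cK$, and $g(Q)-Q\in\cK$ for all $g\in G$.
\end{thm}

Formula \eqref{index} already limits the groups for which $\gamma$ can live on the principal series.

\begin{prop}\label{necessary}
If $\rank M<\rank K$, then $\gamma$ is not represented by a Fredholm $G$-module on a finite sum of unitary principal series representations induced from $P$.
\end{prop}

\begin{proof}
Formula \eqref{index} is unaffected by continuous parameters. If such a module existed its index would be $1$, so there would be $\eta\in R(M)$ with $\int_K f=\int_M f\bar\eta$ for all $f\in R(K)\otimes\C$. The Krull dimensions of $R(K)\otimes\C$ and $R(M)\otimes\C$ are the ranks of $K$ and $M$ \cite{Seg}. Hence some nonzero $r\in R(K)\otimes\C$ vanishes on $M$. Taking $f=|r|^2$ gives a contradiction.
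\end{proof}

From now on we assume that
\[ \rank M=\rank K. \]
This holds exactly when $G$ has one conjugacy class of Cartan subgroups, that is, when every noncompact simple factor of its Lie algebra is complex or is one of $\mathfrak{so}(2m+1,1)$, $\mathfrak{sl}(n,\mathbb H)$, $\mathfrak e_{6(-26)}$. Fix a maximal torus $T$ of $M$. It is also maximal in $K$. Choose positive roots for $(K,T)$, and hence for $(M,T)$, with half-sums $\rho_K$ and $\rho_M$. If $G$ is complex, then $M=T$ and $\rho_M=0$, and most of the next lemma is obvious.

\begin{lem}\label{structure}
The following statements hold.
\begin{enumerate}
\item Each $\Nb_\alpha$ is a vector group on which $A$ acts by the character $e^{-\alpha}$.
\item The group $M$ is connected and $K$ is semisimple. If $G$ is simply connected, then $\rho_K$ and $\rho_M$ are weights of $T$.
\item The group $W$ is identified with the subgroup of the Weyl group $W_K$ that preserves the positive roots of $M$. We have $W_K=W_M\rtimes W$, and $w\in W$ has determinant $(-1)^{\ell(w)}$ on the Lie algebra of $T$.
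\end{enumerate}
\end{lem}

\begin{proof}
The simple subalgebra of real rank one attached to $\alpha$ inherits the equality of ranks, so it is some $\mathfrak{so}(2m+1,1)$. This gives (1), with $\dim\Nb_\alpha=2m$. All Bruhat cells of $X$ are therefore even-dimensional, so $X$ is simply connected and has Euler characteristic $|W|$. It follows that $M$ is connected and that $|W_K|/|W_M|=|W|$.

For the simply connected simple factors, the pair $(K,M)$ is one of
\[ (K,K),\quad (K,T),\quad (Spin(2m+1),Spin(2m)),\quad (Sp(n),Sp(1)^n),\quad (F_4,Spin(8)). \]
In each case $K$ is simply connected, and $M$ is a torus or is simply connected. This proves (2).

Each $w\in W$ has a representative, unique modulo $T$, that normalizes $T$ and preserves the positive roots of $M$. This embeds $W$ in $W_K$, meeting $W_M$ trivially, and counting gives the semidirect product decomposition. Finally, $s_\alpha$ acts as the reflection in a short root of $\mathfrak{so}(2m+1)$, so it has determinant $-1$.
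\end{proof}

Let us call $\sigma\in\widehat M$ \emph{regular} if its stabilizer in $W$ is trivial.

\begin{thm}\cite{Bru,KS1,KS2}\label{KS}
Let $\sigma\in\widehat M$ be regular. Then $H_\sigma$ is irreducible. For each $\beta\in\Delta$ there is a unitary intertwining operator $I_\beta:H_\sigma\to H_{s_\beta\sigma}$, given on $L^2(\Nb,E_\sigma)$ by
\[ (I_\beta\xi)(x)=\mathrm{p.v.}\int_{\Nb_\beta}\kappa(v)\,\xi(xv)\,dv. \]
Here $\kappa:\Nb_\beta\setminus\{0\}\to\Hom(E_\sigma,E_{s_\beta\sigma})$ is smooth, is homogeneous of degree $-\dim\Nb_\beta$, and has mean value zero on spheres.
\end{thm}

The irreducibility is Bruhat's criterion. The operator is obtained by induction in stages from the rank one operator of Knapp and Stein. The mean value of $\kappa$ vanishes because it intertwines the inequivalent representations $\sigma$ and $s_\beta\sigma$. For complex $G$ we have $\Nb_\beta=\C$, and $\kappa(z)$ is a multiple of $(z/|z|)^n|z|^{-2}$ for a nonzero integer $n$.

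\section{Analysis of Singular Integrals using Almost Orthogonality}

In this section $L$ is a simply connected nilpotent Lie group generated by two closed subgroups $U$ and $V$, both of them vector groups. We assume that for each $s>0$ there is an automorphism $\delta_s$ of $L$ that is the identity on $U$ and is multiplication by $s$ on $V$. We fix a norm on the Lie algebra of $L$ and write $|n|=\|\log n\|$ for $n\in L$.

We regard elements of $L$, $C_c^\infty(U)$ and $C_c^\infty(V)$ as measures on $L$, and write convolution as multiplication. For a finite measure $\nu$ put $\|\nu\|=\sup_\pi\|\pi(\nu)\|$, the supremum being over all unitary representations of $L$. This norm is invariant under automorphisms and is bounded by the total variation. The letter $C$ denotes constants that may change from line to line.

The following smoothing estimate is of a type found in \cite{Chr,RS}. We include its proof.

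\begin{lem}\label{smoothing}
Let $\varphi\in C_c^\infty(U)$ and $\psi\in C_c^\infty(V)$, and put $S=\psi\varphi$. There are $C,\varepsilon>0$ such that
\[ \|(n-1)S\|+\|S(n-1)\|\le C|n|^\varepsilon\qquad\text{for all } n\in L. \]
\end{lem}

\begin{proof}
We may assume $0<|n|\le1$. Put $B=SS^*$. The measure $B^m$ is the image of a smooth compactly supported density $h$ under the multiplication map
\[ \Phi:(V\times U\times U\times V)^m\longrightarrow L, \]
which is polynomial in exponential coordinates. Since $U$ and $V$ generate $L$, the image of $\Phi$ has positive measure for some $m$, which we now fix. By Sard's theorem the polynomial $p=\det(d\Phi\,d\Phi^{\mathsf T})$ is not zero.

Write $n=\exp Y$, and let $Y$ also denote the vector field that generates left translation by $\exp tY$. By Cramer's rule there is a polynomial vector field $Z$, depending linearly on $Y$, with $d\Phi(Z)=p\cdot(Y\circ\Phi)$. Choose a smooth function $\theta:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $0<t\le1$ write
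\[ h=h_0+h_1,\qquad h_1=\theta(p/t)\,h. \]
The sublevel set estimate for a nonzero polynomial gives $\|h_0\|_1\le Ct^c$ for some $c>0$. For a test function $f$ on $L$, integration by parts gives
\[ \Bigl|\int (Yf)\circ\Phi\;h_1\Bigr|=\Bigl|\int f\circ\Phi\;\operatorname{div}(h_1Z/p)\Bigr|\le C|n|\,t^{-2}\,\|f\|_\infty. \]
Integrating along the flow of $Y$, we see that $(n-1)\Phi_*h_1$ has total variation at most $C|n|t^{-2}$. With $t=|n|^{1/3}$ we obtain $\|(n-1)B^m\|\le C|n|^{c'}$ for some $c'>0$.

Now let $\xi$ be a unit vector in a unitary representation, and put $\zeta=(n-1)^*\xi$, so that $\|\zeta\|\le2$. H\"older's inequality for the spectral measure of the positive operator $B$ gives
\[ \|S^*\zeta\|^2=\langle B\zeta,\zeta\rangle\le\|\zeta\|^{2-2/m}\langle B^m\zeta,\zeta\rangle^{1/m}\le C\|(n-1)B^m\|^{1/m}. \]
This bounds $\|(n-1)S\|$. The same argument with $U$ and $V$ interchanged bounds $\|(n^{-1}-1)S^*\|=\|S(n-1)\|$.
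\end{proof}

Let $\kappa$ be a smooth function on $V\setminus\{0\}$ that is homogeneous of degree $-\dim V$ and has mean value zero on spheres. A radial dyadic partition of unity gives
\[ \kappa=\sum_{j\in\Z}\psi_j,\qquad \psi_j=(\delta_{2^j})_*\psi,\qquad \psi\in C_c^\infty(V),\qquad \int\psi=0. \]
The series of Fourier transforms $\sum_j\widehat\psi_j$ converges pointwise and boundedly. So in every unitary representation $\pi$ of $L$, the series $\sum_j\pi(\psi_j)$ converges strongly to a bounded operator, the principal value integral $\pi(\kappa)$.

\begin{defn}
A subset $\cS$ of the space of $\pi$ is \emph{$U$-equicontinuous} if it is bounded and $\sup_{\xi\in\cS}\|\pi(u)\xi-\xi\|\to0$ as $u\to1$ in $U$.
\end{defn}

\begin{prop}\label{estimate}
The operator $\pi(\kappa)$ maps $U$-equicontinuous sets to $U$-equicontinuous sets.
\end{prop}

\begin{proof}
If $\cS$ is $U$-equicontinuous, then $\pi(\varphi)\xi\to\xi$ uniformly for $\xi\in\cS$ as $\varphi$ runs through an approximate identity in $C_c^\infty(U)$. It therefore suffices to prove, for fixed $\varphi\in C_c^\infty(U)$, that
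\begin{equation}\label{goal}
\|(\pi(a)-1)\pi(\kappa)\pi(\varphi)\|\longrightarrow0\qquad\text{as } a\to1 \text{ in } U.
\end{equation}
Assume $|a|\le1$, and put $S=\psi\varphi$, $S_j=\psi_j\varphi$ and $b_j=(a-1)S_j$. The operator in \eqref{goal} is $\sum_j\pi(b_j)$. Because the dilations fix $a$ and $\varphi$, we have $S_j=(\delta_{2^j})_*S$ and $b_j=(\delta_{2^j})_*b_0$. Lemma~\ref{smoothing} then gives
\begin{equation}\label{size}
\|b_j\|=\|(a-1)S\|\le C|a|^\varepsilon\qquad\text{for all } j.
\end{equation}

Let $k\le j$. Suppose that $v'=uvu^{-1}$, with $u\in U$ and $v\in V$ in fixed compact sets. Then $|\delta_sv'|\le Cs$ for all $s>0$, since $\log\delta_sv'=s\operatorname{Ad}(u)\log v$. Applying $\delta_{2^{-j}}$ and Lemma~\ref{smoothing}, we find that
\begin{equation}\label{decay}
\|S_j^*(\delta_{2^k}v'-1)\|+\|(\delta_{2^k}v'-1)S_j^*\|\le C2^{-\varepsilon(j-k)}.
\end{equation}
Since $\int\psi=0$, we have for $u_0\in U$ the two identities
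\[ u_0S_k=\int\psi(v)\bigl(\delta_{2^k}(u_0vu_0^{-1})-1\bigr)\,dv\;u_0\varphi, \]
\[ S_k=\iint\psi(v)\varphi(u)\;u\bigl(\delta_{2^k}(u^{-1}vu)-1\bigr)\,du\,dv. \]
The first identity and \eqref{decay} bound $\|S_j^*u_0S_k\|$ by $C2^{-\varepsilon(j-k)}$ for $|u_0|\le1$. The second gives the same bound for $\|S_kS_j^*\|$. Now
\[ b_j^*b_k=S_j^*(2-a-a^{-1})S_k,\qquad b_kb_j^*=(a-1)S_kS_j^*(a-1)^*. \]
Taking adjoints to cover the case $k>j$, and using \eqref{size}, we obtain for all $j$ and $k$
\[ \|b_j^*b_k\|+\|b_jb_k^*\|\le C\min\bigl(|a|^{2\varepsilon},2^{-\varepsilon|j-k|}\bigr)\le C|a|^\varepsilon2^{-\varepsilon|j-k|/2}. \]
By the Cotlar-Stein lemma, every finite partial sum of $\sum_j\pi(b_j)$ has norm at most $C|a|^{\varepsilon/2}$. The strong limit obeys the same bound, which proves \eqref{goal}.
\end{proof}

\section{Analysis of the Intertwining Operators}

We return to the flag manifold. For $\alpha\in\Delta$, let $\cW_\alpha\subseteq H_\sigma$ be the Sobolev space of sections whose first derivatives along the fibers of $X\to G/P_\alpha$ are square-integrable. Viewing sections as functions on $K$, these are the derivatives for right translation by $K_\alpha$.

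\begin{defn}
A subset $\cS\subseteq H_\sigma$ is \emph{$\alpha$-regular} if, for every $\varepsilon>0$, it lies within $H_\sigma$-distance $\varepsilon$ of a bounded subset of $\cW_\alpha$.
\end{defn}

Compact sets are $\alpha$-regular, and so are finite sums and uniform limits of $\alpha$-regular sets. Smooth functions on $X$ and elements of $G$ act boundedly on $\cW_\alpha$, the latter because they preserve the fibration. Hence $C(X)$ and $G$ preserve $\alpha$-regular sets. In the next lemma $\Nb_\alpha$ acts on $L^2(\Nb,E_\sigma)$ by right translation.

\begin{lem}\label{regular}
Let $\cS\subseteq H_\sigma$ and $\chi\in C_c^\infty(\Nb)$.
\begin{enumerate}
\item If $\cS$ is $\alpha$-regular, then $\chi\cS$ is $\Nb_\alpha$-equicontinuous.
\item If $\cS$ is $\Nb_\alpha$-equicontinuous, then $\chi\cS$ is $\alpha$-regular.
\item If $\cS$ is $\alpha$-regular for every $\alpha\in\Delta$, then $\cS$ is precompact.
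\end{enumerate}
\end{lem}

\begin{proof}
For sections supported in a fixed compact subset of the big cell, the norm of $\cW_\alpha$ is equivalent to the Sobolev norm defined by right translation by $\Nb_\alpha$. Sets that are bounded in the latter norm are $\Nb_\alpha$-equicontinuous, which gives (1). Conversely, an $\Nb_\alpha$-equicontinuous set is uniformly approximated by its convolutions with functions in $C_c^\infty(\Nb_\alpha)$. These convolutions are bounded in the Sobolev norm, which gives (2).

For (3), regard $\cS$ as a subset of $L^2(K,E_\sigma)$, on which $K$ acts by right translation $R$, and put
\[ \omega(k)=\sup_{\xi\in\cS}\|R(k)\xi-\xi\|. \]
Then $\omega(k^{-1})=\omega(k)$ and $\omega(kk')\le\omega(k)+\omega(k')$, and the restriction of $\omega$ to each $K_\alpha$ tends to $0$ at the identity. The connected groups $K_\alpha$ generate $K$. So by Sard's theorem some multiplication map $K_{\alpha_1}\times\dots\times K_{\alpha_n}\to K$ has a regular point, and by analyticity its regular points are dense. It follows that $\{\omega<\varepsilon\}$ has nonempty interior for each $\varepsilon>0$, and hence that $\{\omega<2\varepsilon\}$ is a neighborhood of the identity. Thus $\cS$ is precompact by the Kolmogorov-Riesz theorem.
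\end{proof}

\begin{prop}\label{multiplier}
Let $\sigma\in\widehat M$ be regular and let $\alpha,\beta\in\Delta$.
\begin{enumerate}
\item The operator $I_\beta$ maps $\alpha$-regular sets to $\alpha$-regular sets.
\item For $f\in C(X)$, the operator $I_\alpha f-fI_\alpha$ maps bounded sets to $\alpha$-regular sets.
\end{enumerate}
\end{prop}

\begin{proof}
Any two points of $X$ lie in a common translate of the big cell. By compactness there is a finite smooth partition of unity $\{\chi_i\}$ on $X$ such that any two of the supports lie in a common translate. The group $G$ commutes with $I_\beta$ and preserves $\alpha$-regular sets. It therefore suffices to prove both statements after multiplying on the left and right by functions $\chi,\chi'\in C_c^\infty(\Nb)$.

By Lemma~\ref{regular}, statement (1) will follow if $I_\beta$ preserves $\Nb_\alpha$-equicontinuous subsets of $L^2(\Nb,E_\sigma)$. If $\beta=\alpha$, this holds because $I_\alpha$ commutes with right translation by the abelian group $\Nb_\alpha$. If $\beta\ne\alpha$, let $L\subseteq\Nb$ be the subgroup generated by $U=\Nb_\alpha$ and $V=\Nb_\beta$. Since $\alpha$ and $\beta$ are linearly independent, conjugation by suitable elements of $A$ provides the automorphisms $\delta_s$ of Section 3. By Theorem~\ref{KS}, each matrix entry of $I_\beta$ has the form $\pi(\kappa)$, where $\pi$ is right translation on $L^2(\Nb)$. So Proposition~\ref{estimate} applies.

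In (2) we may assume that $f$ is smooth. The localized operator is then $\xi\mapsto\int_{\Nb_\alpha}k(x,v)\xi(xv)\,dv$, where
\[ k(x,v)=\chi(x)\,\kappa(v)\bigl(f(xv)-f(x)\bigr)\chi'(xv). \]
This kernel is compactly supported and is bounded by $C|v|^{1-\dim\Nb_\alpha}$. Using a smooth cutoff, split it into a part supported in $|v|\le t$ and a smooth part. The first part defines an operator of norm $O(t)$. The second defines a bounded operator into $\cW_\alpha$, since derivatives along $\Nb_\alpha$ can be moved onto the kernel. Letting $t\to0$ proves (2).
\end{proof}

Fix a regular $\sigma\in\widehat M$. For each $w\in W$ choose a unitary intertwining operator
\[ T_w:H_\sigma\longrightarrow H_{w^{-1}\sigma}. \]
By irreducibility, $T_{ws_\alpha}T_w^*$ is a scalar multiple of $I_\alpha$, and each of $T_w$ and $T_w^*$ is a scalar multiple of a product of operators $I_\beta$. We use these operators to move all the multiplication actions of $C(X)$ onto the single space $H_\sigma$.

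\begin{defn}\label{ideals}
For $w\in W$ and $f\in C(X)$, put $\phi_w(f)=T_w^*fT_w$. Let $\cA$ be the $C^*$-algebra of operators on $H_\sigma$ generated by $\cK$ and all the $\phi_w(f)$. For $\alpha\in\Delta$, let $J_\alpha$ be the closed ideal of $\cA$ generated by the differences
\[ \phi_w(f)-\phi_{ws_\alpha}(f),\qquad w\in W,\ f\in C(X). \]
\end{defn}

We have $g(\phi_w(f))=\phi_w(g\cdot f)$. So $\cA$ is a separable $G$-invariant algebra of $G$-continuous operators, and the ideals $J_\alpha$ are invariant.

\begin{thm}\label{compact}
The intersection $\bigcap_{\alpha\in\Delta}J_\alpha$ consists of compact operators.
\end{thm}

\begin{proof}
Fix $\alpha$. The operators $T$ on $H_\sigma$ such that $T$ and $T^*$ preserve $\alpha$-regular sets form a $C^*$-algebra. Those for which $T$ and $T^*$ map bounded sets to $\alpha$-regular sets form a closed ideal in it. By Proposition~\ref{multiplier}(1), the operators $T_w$ and $T_w^*$ preserve $\alpha$-regular sets, so the algebra contains $\cA$. With $I=T_{ws_\alpha}T_w^*$ we have
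\[ \phi_w(f)-\phi_{ws_\alpha}(f)=T_{ws_\alpha}^*(If-fI)T_w, \]
so by Proposition~\ref{multiplier}(2) the ideal contains $J_\alpha$. Thus an operator lying in every $J_\alpha$ maps the unit ball to a set that is $\alpha$-regular for every $\alpha$. It is compact by Lemma~\ref{regular}(3).
\end{proof}

\section{Construction of the Fredholm Module using the Bruhat Order}

Theorem~\ref{compact} allows us to divide the identity operator into pieces, on each of which one of the ideals $J_\alpha$ is negligible.

\begin{lem}\label{partition}
There are positive $G$-continuous operators $Q_\alpha$ on $H_\sigma$, for $\alpha\in\Delta$, such that $\sum_\alpha Q_\alpha=1$ and
\[ Q_\alpha J_\alpha\subseteq\cK,\qquad [Q_\alpha,\cA]\subseteq\cK,\qquad [Q_\alpha,Q_\beta]\in\cK,\qquad g(Q_\alpha)-Q_\alpha\in\cK \]
for all $\alpha,\beta\in\Delta$ and $g\in G$.
\end{lem}

\begin{proof}
We prove this for any algebra $\cA$ as in Theorem~\ref{technical} and any invariant ideals $J_1,\dots,J_r$ whose product lies in $\cK$, by induction on $r$. If $r=1$, take $Q_1=1$. If $r>1$, apply Theorem~\ref{technical} to $J=J_1$ and $J'=J_2\cdots J_r$ to obtain an operator $Q$.

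The algebra $\cA'$ generated by $\cA$, $Q$ and $1$ again satisfies the hypotheses, and $Q$ is central in it modulo $\cK$. For $i\ge2$, let $J_i'$ be the ideal of $\cA'$ generated by $(1-Q)J_i$ and $\cK$. These ideals are invariant, and their product lies in $\cK$ because $(1-Q)J'\subseteq\cK$. Induction gives operators $Q_2',\dots,Q_r'$ for them. Then
\[ Q_1=Q,\qquad Q_i=(1-Q)^{1/2}Q_i'(1-Q)^{1/2}\quad(i\ge2) \]
have the required properties.
\end{proof}

We next construct the matrix into which these operators will be substituted. Write $w\to w'$ if $w<w'$ in the Bruhat order and $\ell(w')=\ell(w)+1$. Let $\C^W$ have basis $\{e_w\}$, graded by length. By \cite[Lemmas 10.3 and 10.4]{BGG}, there are signs $\epsilon(w',w)=\pm1$ such that the operator
\[ e_w\longmapsto\sum_{w\to w'}\epsilon(w',w)\,e_{w'} \]
has square zero.

For $\alpha\in\Delta$, let $W^\alpha$ be the subgroup generated by the simple reflections other than $s_\alpha$, and let $h_\alpha(w)$ be the length of the shortest element of $wW^\alpha$. Passing to shortest coset representatives preserves the Bruhat order \cite[Proposition 2.5.1]{BB}. So if $w\to w'$, then $h_\alpha(w')\ge h_\alpha(w)$, with equality if and only if $w^{-1}w'\in W^\alpha$.

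\begin{defn}
For $t=(t_\alpha)_{\alpha\in\Delta}$ and $w\to w'$, put
\[ m_{w'w}(t)=\prod_{\alpha\in\Delta}t_\alpha^{\,h_\alpha(w')-h_\alpha(w)}, \]
and define an operator $d(t)$ on $\C^W$ by
\[ d(t)e_w=\sum_{w\to w'}\epsilon(w',w)\,m_{w'w}(t)\,e_{w'}. \]
\end{defn}

Thus the monomial $m_{w'w}$ is divisible by $t_\alpha$ exactly when $s_\alpha$ occurs in the reduced expressions for $w^{-1}w'$.

\begin{lem}\label{bruhat}
For every nonzero $t\in\R^\Delta$, the operator $d(t)+d(t)^*$ is invertible.
\end{lem}

\begin{proof}
The product of the monomials along a path $w\to w'\to w''$ depends only on $w$ and $w''$. Hence $d(t)^2=0$. Choose $\alpha$ with $t_\alpha\ne0$, and filter $\C^W$ by the function $\sum_{\beta\ne\alpha}h_\beta$, which $d(t)$ does not decrease. The arrows that preserve this function are those with $w^{-1}w'\in\bigcap_{\beta\ne\alpha}W^\beta=\{1,s_\alpha\}$. They match the elements of $W$ in pairs $\{w,ws_\alpha\}$, and their coefficients are powers of $t_\alpha$ up to sign. The associated graded complex is therefore acyclic, and so is the complex $(\C^W,d(t))$. By finite-dimensional Hodge theory, $d(t)+d(t)^*$ is invertible.
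\end{proof}

\begin{thm}\label{module}
For every regular $\sigma\in\widehat M$ there is a principal Fredholm $G$-module over $C(X)$ whose Hilbert space is $\bigoplus_{w\in W}H_{w\sigma}$, graded by the parity of $\ell(w)$.
\end{thm}

\begin{proof}
Using the operators $T_w$, identify this Hilbert space with $\C^W\otimes H_\sigma$. Then $G$ acts on the second factor, and $f\in C(X)$ acts by the diagonal matrix $\phi(f)$ with entries $\phi_w(f)$. Fix an ordering of $\Delta$, and let $d(Q)$ be the matrix obtained by substituting $Q_\alpha$ for $t_\alpha$ in $d(t)$. Put
\[ D=d(Q)+d(Q)^*. \]
This operator is odd, self-adjoint and $G$-continuous, and $g(D)-D$ is compact for all $g\in G$.

In the Calkin algebra the $Q_\alpha$ become commuting positive elements with sum $1$. Their joint spectrum lies in the simplex $\{t\ge0,\ \sum t_\alpha=1\}$, on which $d(t)+d(t)^*$ is invertible by Lemma~\ref{bruhat}. Hence $D$ is invertible modulo $\cK$.

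Modulo $\cK$, the entry of $[d(Q),\phi(f)]$ corresponding to an arrow $w\to w'$ is
\[ \epsilon(w',w)\,m_{w'w}(Q)\bigl(\phi_w(f)-\phi_{w'}(f)\bigr), \]
and all other entries are zero. Choose a reduced expression $w^{-1}w'=s_{\alpha_1}\cdots s_{\alpha_k}$. By telescoping, $\phi_w(f)-\phi_{w'}(f)$ lies in $J_{\alpha_1}+\dots+J_{\alpha_k}$. The monomial $m_{w'w}$ is divisible by each $t_{\alpha_i}$, and $Q_{\alpha_i}J_{\alpha_i}\subseteq\cK$. So the entry is compact. Taking adjoints, we see that $D$ commutes with $C(X)$ modulo $\cK$.

Finally, let $F=\theta(D)$, where $\theta$ is an odd continuous real function that agrees with the sign function on the essential spectrum of $D$. Then $F^2-1$ is compact, and $F$ inherits the other properties of $D$.
\end{proof}

We denote the class of this module by $x_\sigma\in KK^G(C(X),\C)$.

\section{Identification of the $\gamma$-Element}

The even and odd parts of the module in Theorem~\ref{module} are equivalent representations of $G$, so its index is zero. The information in $x_\sigma$ is carried by the action of $C(X)$, and we recover it by twisting with vector bundles.

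A finite-dimensional unitary representation $\eta$ of $M$, extended trivially to $P$, defines a $G$-equivariant Hermitian vector bundle on $X$. Its module of continuous sections, with the zero operator, gives a class $[\eta]\in KK^G(C(X),C(X))$. Tensoring this module with $H_\sigma$ over $C(X)$ yields $H_{\eta\otimes\sigma}$, and the Kasparov product is represented on the tensor product of the two modules. Therefore the product $[\eta]\cdot x_\sigma$ is represented by a principal module on
\begin{equation}\label{twist}
\bigoplus_{w\in W}H_{\eta\otimes w\sigma}.
\end{equation}

Suppose for the moment that $G$ is simply connected. For a dominant weight $\Lambda$, let $\tau_\Lambda$ be the irreducible representation of $K$ with highest weight $\Lambda$. Let $\sigma_\Lambda$ be the irreducible representation of $M$ with highest weight $\Lambda+\rho_K-\rho_M$. By Lemma~\ref{structure}, this representation exists, and $w\sigma_\Lambda$ has highest weight $w(\Lambda+\rho_K)-\rho_M$. In particular $\sigma_\Lambda$ is regular. Put
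\[ s=\sum_{w\in W}(-1)^{\ell(w)}w\sigma_0\in R(M). \]
Comparing Weyl's character formulas for $K$ and $M$, and using Lemma~\ref{structure}(3), we obtain the identity of Gross, Kostant, Ramond and Sternberg \cite{GKRS}:
\begin{equation}\label{multiplet}
\sum_{w\in W}(-1)^{\ell(w)}w\sigma_\Lambda=\tau_\Lambda|_M\cdot s.
\end{equation}
The character of $s$ is the quotient of the two Weyl denominators. So $s$ is the difference of the half-spin representations of $M$ associated with the tangent space of $X$.

\begin{lem}\label{computation}
The index of $[\sigma_0^*]\cdot x_{\sigma_\Lambda}$ in $R(K)$ is $\tau_\Lambda$.
\end{lem}

\begin{proof}
The equation $w(\Lambda'+\rho_K)=\rho_K$, with $\Lambda'$ dominant, forces $w=1$ and $\Lambda'=0$. So \eqref{multiplet} shows that $\langle\sigma_0,\tau_{\Lambda'}s\rangle_M$ is $1$ if $\Lambda'=0$ and is $0$ otherwise. By linearity, $\langle\sigma_0,\tau's\rangle_M=\langle1,\tau'\rangle_K$ for all $\tau'\in R(K)$. By \eqref{index}, \eqref{twist} and \eqref{multiplet}, the multiplicity of $\tau\in\widehat K$ in the index is
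\[ \langle\tau,\sigma_0^*\tau_\Lambda s\rangle_M=\langle\sigma_0,\tau^*\tau_\Lambda s\rangle_M=\langle1,\tau^*\tau_\Lambda\rangle_K=\langle\tau,\tau_\Lambda\rangle_K. \qedhere \]
\end{proof}

We can now prove the main result. In its statement $\sigma_\Lambda$ and $\sigma_0$ are defined using the universal cover of $G$.

\begin{thm}\label{main}
Let $G$ be a noncompact connected semisimple Lie group with finite center. The element $\gamma\in R(G)$ is represented by a Fredholm $G$-module on a finite sum of unitary principal series representations induced from $P$ if and only if $G$ has one conjugacy class of Cartan subgroups.

In that case, for each $\tau_\Lambda\in\widehat K$, the element of $\gamma R(G)$ that restricts to $\tau_\Lambda$ is represented by a principal Fredholm $G$-module over $C(X)$ on
\[ \bigoplus_{w\in W}H_{\sigma_0^*\otimes w\sigma_\Lambda}, \]
graded by the parity of $\ell(w)$. The choice $\Lambda=0$ gives $\gamma$. If $G$ is complex, this Hilbert space is $\bigoplus_{w\in W}H_{w(\Lambda+\rho)-\rho}$, where $\rho=\rho_K$.
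\end{thm}

\begin{proof}
Necessity is Proposition~\ref{necessary}. Suppose that $\rank M=\rank K$. Since $K$ is semisimple, the universal cover of $G$ has finite center, and we may form the principal module representing $[\sigma_0^*]\cdot x_{\sigma_\Lambda}$ for that group. The center lies in $T$ and acts on each $\sigma_0^*\otimes w\sigma_\Lambda$ by the central character of $\tau_\Lambda$. So the kernel of the covering map acts trivially, and we obtain a Fredholm $G$-module over $C(X)$.

By Theorem~\ref{gamma}, $\gamma$ fixes its class in $KK^G(C(X),\C)$. The class in $R(G)$ obtained by forgetting the action of $C(X)$ therefore lies in $\gamma R(G)$. It restricts to $\tau_\Lambda$ by Lemma~\ref{computation}, and by Theorem~\ref{gamma} this property determines it. When $\Lambda=0$ it must be $\gamma$.
\end{proof}

For complex $G$, the summand $H_\Lambda$ belonging to $w=1$ is the representation that Higson's bijection attaches to $\tau_\Lambda$. Each of the other summands has a strictly larger minimal $K$-type, since $w(\Lambda+\rho)-\rho$ is conjugate to $\Lambda+(\rho-w^{-1}\rho)$. In this sense Higson's bijection gives the leading term of Kasparov's isomorphism $R(K)\cong\gamma R(G)$.

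The same modules exhaust the equivariant $K$-homology of the flag manifold.

\begin{thm}\label{fundamental}
Let $G$ be simply connected, with one conjugacy class of Cartan subgroups. Then $x_{\sigma_0}$ is the unique class in $KK^G(C(X),\C)$ that restricts to the class of the $K$-invariant Dirac operator on $X$. The map $\eta\mapsto[\eta]\cdot x_{\sigma_0}$ is an isomorphism from $R(M)$ onto $KK^G(C(X),\C)$. In particular, every class in this group is represented by a principal module.
\end{thm}

\begin{proof}
By Theorem~\ref{gamma}, restriction identifies $KK^G(C(X),\C)$ with $KK^K(C(X),\C)$. The even-dimensional manifold $X$ has a $K$-invariant spin structure, because $\rho_K-\rho_M$ is a weight of $T$. Orient $X$ so that the difference of the half-spin representations is $s$, and let $y$ be the class of the Dirac operator. By Poincar\'e duality \cite[Section 4]{Kas88}, the map $\eta\mapsto[\eta]\cdot y$ is an isomorphism from $R(M)=K_K^0(X)$ onto $KK^K(C(X),\C)$. So $x_{\sigma_0}$ restricts to $[\eta_0]\cdot y$ for some $\eta_0\in R(M)$.

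Twist both classes by an arbitrary $\eta$, and compare the multiplicities of the trivial representation of $K$ in the two indices. This gives $\langle1,\eta s\rangle_M=\langle1,\eta\eta_0s\rangle_M$ for all $\eta$, so that $s=\eta_0s$. Since $M$ is connected, $R(M)$ is a domain, and therefore $\eta_0=1$.
\end{proof}

We conclude with the statement announced in the introduction, which makes no reference to $KK$-theory.

\begin{cor}\label{unitary}
Let $G$ be a connected complex semisimple group. There is a $K$-equivariant unitary operator
\[ \mathcal U:\bigoplus_{\ell(w)\text{ even}}H_{w\rho-\rho}\longrightarrow\C\oplus\bigoplus_{\ell(w)\text{ odd}}H_{w\rho-\rho} \]
such that $g\,\mathcal U-\mathcal U g$ is compact for every $g\in G$. Here $G$ acts trivially on $\C$.
\end{cor}

\begin{proof}
Take the module of Theorem~\ref{main} with $\Lambda=0$ and with $F$ commuting with $K$. Let $F^+$ be the component of $F$ from the even part to the odd part. It is unitary modulo $\cK$, so it differs by a compact operator from the partial isometry in its polar decomposition. Its index is the trivial representation, so its kernel is isomorphic, as a representation of $K$, to the direct sum of $\C$ and its cokernel. Adding a $K$-equivariant unitary operator between these two finite-dimensional spaces to the partial isometry gives $\mathcal U$.
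\end{proof}

The $\gamma$-element of a closed subgroup is the restriction of that of the ambient group. So Theorem~\ref{main} for $SL(n,\C)$ also places on a complex flag manifold the $\gamma$-element of each closed subgroup of $SL(n,\C)$, for instance of each discrete subgroup. This applies as well to the finite extensions of complex semisimple groups studied in \cite{Sku}, since each of them embeds as a closed subgroup of some $SL(n,\C)$.

\end{document}
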